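\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{exam}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}

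\title{Failure of Cancellation for Simply Connected Weinstein Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cancellation problem for the factor $T^*S^1\cong\C^*$ in symplectic topology. For $n=5$ and every $n\geq7$ we construct infinitely many simply connected Weinstein manifolds $X_j$ of dimension $2n$ which are pairwise not symplectomorphic, while the products $X_j\times T^*S^1$ are all exact symplectomorphic. The $X_j$ are diffeomorphic and have equivalent wrapped Fukaya categories. They are distinguished by Reidemeister torsion, taken with local systems on Lagrangians which do not extend to the ambient manifold. For this we show that, in a Weinstein manifold with $c_1=0$, the Floer torsion of a closed exact Lagrangian brane against an acyclic twisted complex is an intersection number.
\end{abstract}

\maketitle

\section{Introduction}

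Take the lens space $N_0=S^5/\mu_5$, and let $t$ generate its fundamental group. The element $t^2+t^3-1$ is a unit of $\Z[\pi_1N_0]$, and gives rise to an $h$-cobordism from $N_0$ to another manifold $N_1$. The two cotangent bundles show that a factor $T^*S^1$ cannot be cancelled from a symplectomorphism.

\begin{prop}\label{prop:intro}
As symplectic manifolds,
\begin{equation}\label{eq:intro}
T^*N_0\times T^*S^1\cong T^*N_1\times T^*S^1,\qquad T^*N_0\not\cong T^*N_1 .
\end{equation}
\end{prop}

This is a direct consequence of the work of Abouzaid--Kragh \cite{AK18}.

\begin{proof}
Multiplying an $h$-cobordism by $S^1$ kills its Whitehead torsion, so $N_0\times S^1$ and $N_1\times S^1$ are diffeomorphic. A symplectomorphism $T^*N_1\to T^*N_0$ would embed $N_1$ in $T^*N_0$ as an exact Lagrangian. By \cite[Thm.~1]{AK18} the two manifolds would then be simple homotopy equivalent, but their Reidemeister torsions differ (see \eqref{eq:rhoNj}).
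\end{proof}

The example rests on the fundamental group, and in smooth topology this is unavoidable. If $M$ and $M'$ are closed simply connected manifolds of dimension at least $5$ with $M\times S^1\cong M'\times S^1$, then $M\cong M'$ by the $h$-cobordism theorem. So the cancellation problem which remains is the simply connected one:
\begin{quote}
\emph{If $X$ and $X'$ are simply connected Weinstein manifolds and $X\times T^*S^1$ is symplectomorphic to $X'\times T^*S^1$, is $X$ symplectomorphic to $X'$?}
\end{quote}

Torsion of Lagrangian Floer complexes was studied by Sullivan \cite{Sul02} and Abouzaid--Kragh \cite{AK18}. Kim \cite{Kim25} asked whether Fukaya categories detect simple homotopy types of Lagrangians. He proved that they do in certain Weinstein manifolds, under hypotheses which include that one of the Lagrangians is homotopy equivalent to the ambient manifold. The theories of \cite{AK18,Kim25} take values in the Whitehead group of the ambient fundamental group, and give no information when that group is trivial.

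We answer the question in the negative, by attaching a subcritical $2$-handle which kills the fundamental group in \eqref{eq:intro}. The symplectomorphism of the products survives this operation. Showing that the manifolds stay distinct meets two difficulties.

\begin{enumerate}
\item The local systems which detect the torsion now exist only on the Lagrangians. One has to show that their Floer torsion is still unchanged when a Lagrangian is replaced by an isomorphic object of the Fukaya category.
\item There is no longer a projection to the zero section, and the structure theorems for nearby Lagrangians do not apply.
\end{enumerate}

We deal with (1) by an intersection formula for torsion, proved in Section~\ref{sec:intersection}. For (2) we resolve an arbitrary closed Lagrangian by the zero section with its various local systems, and use an invariant which can be read off from any such resolution.

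\begin{theorem}\label{thm:main}
Let $n=5$ or $n\geq 7$. There is an infinite sequence of simply connected finite type Weinstein manifolds $X_j$ of dimension $2n$ with the following properties.
\begin{enumerate}
\item The $X_j$ are diffeomorphic, by diffeomorphisms which preserve the almost complex structures up to homotopy. Their wrapped Fukaya categories $\Tw\cW(X_j)$ are equivalent over $\Z$.
\item If $Q$ is a closed connected manifold with $\chi(Q)=0$, for instance $Q=S^1$, then the manifolds $X_j\times T^*Q$ are all exact symplectomorphic.
\item If $Q$ is a closed simply connected spin manifold with $\chi(Q)\neq0$, for instance a point, then the manifolds $X_j\times T^*Q$ are pairwise not symplectomorphic.
\end{enumerate}
\end{theorem}

No condition at infinity is imposed on the symplectomorphisms in (3). By \cite{CE12} the $X_j$ may be taken to be Stein.

\begin{exam}
For $n=2k-1$, the $X_j$ have the form $T^*N_j\cup(\text{$2$-handle})$, where $N_j$ is $h$-cobordant to $S^{2k-1}/\mu_5$. The closed Lagrangian branes of this manifold fall into five mutually orthogonal blocks. The Floer torsions between two different blocks generate one of the two groups
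\[
\Bigl(\tfrac k4\log5\pm\bigl(\tfrac k2+4j\bigr)\log\tfrac{1+\sqrt5}2\Bigr)\Z\subset\R ,
\]
and these groups determine $j$.
\end{exam}

\begin{rem}
Simply connected Weinstein manifolds which are distinct but have equivalent wrapped Fukaya categories were already known, namely cotangent bundles of exotic spheres \cite{Abo12b}. The new feature of Theorem~\ref{thm:main} is the combination of (2) and (3). Courte \cite{Cou14} used $h$-cobordisms to disprove a related cancellation statement, for symplectizations of non-simply connected contact manifolds.
\end{rem}

\begin{rem}
We do not settle the cancellation problem for $n\leq4$ or $n=6$, nor for contractible Weinstein manifolds.
\end{rem}

The intersection formula holds with no assumption on fundamental groups. We write $\tau(L,\cK)\in\R$ for the logarithmic torsion of the Floer complex of a brane $L$ with a twisted complex $\cK$.

\begin{theorem}[Theorem~\ref{thm:intersection}]
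Let $X^{2n}$ be a Weinstein manifold with $c_1(X)=0$, and let $\cK$ be a twisted complex of closed branes which is isomorphic to zero. There is a class $c(\cK)\in H_n(X;\R)$ such that
\[
\tau(L,\cK)=[L]\cdot c(\cK)
\]
for every closed brane $L$.
\end{theorem}

The idea of computing torsion from an action filtration created by a large Hamiltonian deformation is due to Abouzaid--Kragh \cite{AK18}. Here the deformation is the Liouville flow, and the cocores take the place of cotangent fibres.

\subsection{Structure of the paper}
Section~\ref{sec:notions} fixes conventions on torsion and Floer complexes. In Section~\ref{sec:construction} we construct the $X_j$ and prove parts (1) and (2) of Theorem~\ref{thm:main}.

Section~\ref{sec:intersection} contains the intersection formula. In Section~\ref{sec:invariant} we turn it into a symplectic invariant and prove part (3). In Section~\ref{sec:lens} we apply the invariant to linear lens spaces and give examples.

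\subsection*{AI statement}
This paper was written by an AI system.

\section{Torsion and Floer-theoretic notions}\label{sec:notions}

We follow Milnor \cite{Mil66} for torsion, Seidel \cite{Sei08} for the Fukaya category, and Ganatra--Pardon--Shende \cite{GPS24} for its wrapped version. Coefficients are in $\C$ unless stated otherwise. All Liouville and Weinstein manifolds are complete and of finite type.

\begin{defi}
A \emph{Hermitian complex} is a finite-dimensional cochain complex $C$ with a Hermitian metric in each degree. If $C$ is acyclic, its \emph{torsion} is
\[
\tau(C)=\sum_i(-1)^i\log\bigl|\det\bigl(d^i:(\ker d^i)^\perp\to\im d^i\bigr)\bigr|\in\R,
\]
with determinants taken in orthonormal bases. For a quasi-isomorphism $f:C\to C'$ of Hermitian complexes we put $\tau(f)=\tau(\Cone f)$.
\end{defi}

\begin{prop}[{see \cite{Mil66} and \cite[\S2]{AK18}}]\label{prop:torsion}\leavevmode
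\begin{enumerate}
\item One has $\tau(C[1])=-\tau(C)$. If $C$ has a filtration with acyclic quotients, then $\tau(C)$ is the sum of their torsions, for the induced metrics.
\item The number $\tau(f)$ depends only on the homotopy class of $f$, and $\tau(gf)=\tau(g)+\tau(f)$. If $C$ and $C'$ are acyclic, then $\tau(f)=\tau(C')-\tau(C)$.
\item If, in orthonormal bases, $f$ is the complexification of a homotopy equivalence of based free $\Z$-complexes, then $\tau(f)=0$.
\end{enumerate}
\end{prop}

Let $M$ be a compact manifold and $\alpha:\pi_1M\to U(1)$ a character with $H^*(M;\alpha)=0$. We write $\rho(M;\alpha)$ for the torsion of the twisted cellular cochain complex. This is the logarithm of the absolute value of Reidemeister torsion. It can be computed from any Morse--Smale complex, and it satisfies $\rho(M\times Q;\alpha)=\chi(Q)\rho(M;\alpha)$.

\begin{defi}
Let $(X,\lambda)$ be a Liouville manifold with a trivialization of its canonical bundle. A \emph{brane} is a connected exact Lagrangian $L$, closed or cylindrical at infinity, together with a grading, a spin structure and a flat Hermitian line bundle $E_L$. We write $f_L$ for a primitive of $\lambda|_L$, and $\cF(X)$ for the Fukaya category of closed branes.
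\end{defi}

The grading orients $L$, and a shift by one reverses the orientation. If $K$ is closed, the Floer complex $CF(L,K)$ is a finite orthogonal sum of Hermitian lines $\Hom(E_L,E_K)$, one for each generator.

A twisted complex $\cK$ consists of closed branes $K_1,\dots,K_\ell$ and a strictly triangular Maurer--Cartan element; shifts are absorbed in the gradings. Then
\[
CF(L,\cK)=\bigoplus_jCF(L,K_j)
\]
is a Hermitian complex, filtered with quotients $CF(L,K_j)$. The same holds for $CF(\cL,\cK)$ when $\cL$ is a second twisted complex. When these complexes are acyclic we denote their torsions by $\tau(L,\cK)$ and $\tau(\cL,\cK)$.

The next statement is proved in \cite[\S3]{AK18} for local systems on the ambient manifold. We give the proof for local systems on the Lagrangians.

\begin{prop}\label{prop:continuation}
Let $L$ be a brane and $K$ a closed brane. The continuation maps of $CF(L,K)$ associated with changes of regular Floer data, or with compactly supported Hamiltonian isotopies of $L$ or $K$, have zero torsion.
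\end{prop}

\begin{proof}
An isotopy can be absorbed into the Floer datum $(H,J)$, so it suffices to treat a path $(H_s,J_s)$ of data with regular ends. For a generic path, each $H_s$ has finitely many chords from $L$ to $K$. Fix $s_0$. Around each chord $x$ of $H_{s_0}$ choose a small ball $\mathcal U_x$ in the space of paths from $L$ to $K$, these balls being pairwise disjoint.

We claim that there are $\varepsilon>0$ and a neighbourhood of $(H_{s_0},J_{s_0})$ with the following property: every solution of a Floer or continuation equation, with data in this neighbourhood and energy less than $\varepsilon$, stays in a single $\mathcal U_x$. Otherwise there is a sequence of solutions whose data converge to $(H_{s_0},J_{s_0})$, whose energies tend to zero, and which after translation lie outside $\bigcup\mathcal U_x$ at time $0$. Exactness excludes bubbling, and the maximum principle keeps the solutions in a compact set. A subsequence therefore converges to a chord outside $\bigcup\mathcal U_x$, which is absurd.

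Now take two regular data sufficiently close to $(H_{s_0},J_{s_0})$. Each of their generators lies in some $\mathcal U_x$, and we filter the two complexes by the action of $x$. The differentials, the continuation maps in both directions, and the homotopies from their composites to the identity all preserve this filtration. On the associated graded complexes they count only solutions of energy less than $\varepsilon$.

Over $\mathcal U_x$ both line bundles have flat unitary trivializations. In these trivializations the associated graded continuation map is the complexification of a homotopy equivalence over $\Z$. By Proposition~\ref{prop:torsion}(1),(3) the continuation map has zero torsion. Finitely many such neighbourhoods cover the path, and Proposition~\ref{prop:torsion}(2) finishes the proof.
\end{proof}

\begin{cor}\label{cor:move}
Suppose that $CF(L,\cK)$ is acyclic. Then $\tau(L,\cK)$ is unchanged by compactly supported Hamiltonian isotopies of $L$ and by changes of the perturbation data involving $L$.

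Moreover, let $K'_j$ be Hamiltonian isotopic to $K_j$, with any consistent regular perturbation data. Then there is a twisted complex $\cK'\cong\cK$ on $K_1',\dots,K'_\ell$ such that $\tau(L,\cK')=\tau(L,\cK)$ for all such $L$.
\end{cor}

\begin{proof}
A change of $L$ or of its data gives a quasi-isomorphism of $\cF(X)$-modules whose linear term is the continuation map.

For the second statement, let $e_j:K_j\to K_j'$ be the continuation elements. They are isomorphisms, and multiplication by $e_j$ is homotopic to the continuation map \cite[\S\S8, 10]{Sei08}. Write $\cK$ as an iterated cone. By induction on $\ell$ we obtain $\cK'$ and a triangular isomorphism $\cK\to\cK'$ with diagonal entries $e_j$.

In both cases the induced map of Floer complexes is filtered, and its graded pieces have zero torsion by Proposition~\ref{prop:continuation}.
\end{proof}

Now let $X^{2n}$ be Weinstein. After a compactly supported exact perturbation of $\lambda$, the Liouville field is Morse--Smale. For each zero of index $n$ we write $C_a$ for its stable manifold, the \emph{core}, and $D_a$ for its unstable manifold, the \emph{cocore}. The skeleton is
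\[
\fc=\fs\sqcup\bigsqcup_aC_a ,
\]
where the union $\fs$ of the subcritical stable manifolds is compact and of dimension less than $n$. Each $C_a$ is open in $\fc$. Each $D_a$ is a properly embedded Lagrangian plane which meets $\fc$ in one point. We fix brane structures on the $D_a$, and orient $C_a$ so that $D_a\cdot C_a=1$.

\begin{prop}\label{prop:known}
The wrapped Fukaya category $\cW$ has the following properties.
\begin{enumerate}
\item The cocores generate $\cW(X)$ \cite{CDGG24}, \cite[Thm.~1.13]{GPS24}.
\item Attaching subcritical handles does not change the $A_\infty$ algebra of the cocores, up to quasi-isomorphism \cite[Cor.~1.29]{GPS24}.
\item The algebra of the cocores of a product is the tensor product of the algebras of the factors \cite[Thm.~1.5]{GPS24}.
\item For $M$ closed, connected and spin, the algebra of a fibre of $T^*M$ is $C_{-*}(\Omega M)$ \cite{Abo12a}.
\item Let $A$ be the plumbing of two copies of $T^*S^3$ at one point. For suitable gradings, the algebra of its two cocores is the $3$-dimensional Ginzburg algebra of the $A_2$ quiver \cite{EL23,Asp23}. In particular its cohomology vanishes in positive degrees, and its $H^0$ is the path algebra of that quiver.
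\end{enumerate}
\end{prop}

We use (1) also for closed branes with a nontrivial flat line bundle. The proof in \cite{GPS24} applies to them with discs weighted by holonomy, since the objects which it splits off are Lagrangian discs, on which the line bundle is trivial.

\section{Subcritical extensions of cotangent bundles}\label{sec:construction}

Let $m=2k-1\geq3$ and let $p$ be an odd prime. By a \emph{homotopy lens space} we mean a closed $m$-manifold $N$ with $\pi_1N=\Z/p$ whose universal cover is a homotopy sphere. Such an $N$ is orientable and spin, with $H^1(N;\Z/2)=0$. The group $\Z/p$ acts trivially on the cohomology of the cover, so $H^*(N;\alpha)=0$ for every character $\alpha\neq1$.

\subsection{The manifolds $N_j$}
In the rest of this section $m\geq5$. Let $N_0=S^{2k-1}/\mu_5$, with $\mu_5$ acting by scalars, and let $t$ be the standard generator of $\pi_1N_0$. The usual cell decomposition gives $\rho(N_0;\alpha)=k\log|\alpha(t)-1|$. The element
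\[
u=t^2+t^3-1\in\Z[\Z/5]
\]
is a unit, with inverse $t+t^4-1$.

Choose an embedded circle $\gamma\subset N_0$ representing $t$, with an open tubular neighbourhood $\nu$. The complement $N_0^\circ=N_0\setminus\nu$ has fundamental group $\Z/5$. Every element of the Whitehead group is the torsion of an $h$-cobordism on $N_0^\circ$ which is a product over a collar of the boundary \cite[\S11]{Mil66}. For $j\geq0$ let $W_j^\circ$ be such an $h$-cobordism with torsion $u^{\pm j}$, and let $N_j^\circ$ be its other end. Put
\[
W_j=W_j^\circ\cup(\nu\times[0,1]),\qquad N_j=N_j^\circ\cup\nu .
\]
Then $N_j$ is a homotopy lens space, homotopy equivalent to $N_0$.

Since $m$ is odd, the duality theorem \cite[\S10]{Mil66} says that the complexes $C^*(W_j,N_0;\alpha)$ and $C^*(W_j,N_j;\alpha)$ have opposite torsions. Computing $\rho(W_j;\alpha)$ from both ends, and choosing the sign in $u^{\pm j}$ suitably, we get
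\[
\rho(N_j;\alpha)=k\log|\alpha(t)-1|-2j\log|\alpha(u)| .
\]
Let $\varphi=(1+\sqrt5)/2$. For $\alpha(t)=e^{\pm2\pi i/5}$ we have $|\alpha(t)-1|^2=\sqrt5/\varphi$ and $|\alpha(u)|=\varphi^2$. For $\alpha(t)=e^{\pm4\pi i/5}$ we have $|\alpha(t)-1|^2=\sqrt5\varphi$ and $|\alpha(u)|=\varphi^{-2}$. Hence
\begin{equation}\label{eq:rhoNj}
\{\rho(N_j;\alpha):\alpha\neq1\}=\Bigl\{\tfrac k4\log5\pm\bigl(\tfrac k2+4j\bigr)\log\varphi\Bigr\}.
\end{equation}

\subsection{The Weinstein manifolds $Y_j$}
Choose metrics on the $N_j$ which agree near $\overline\nu$. A unit conormal field along $\gamma$ defines an isotropic circle in $S^*N_j|_\nu$, the same for all $j$. Attach a Weinstein $2$-handle to $D^*N_j$ along this circle, with attaching region over $\nu$, and let $Y_j$ be the completion. The handle is subcritical, and $Y_j\simeq N_j\cup_\gamma e^2$ is simply connected.

The framings of the handle form a torsor over $\pi_1U(m-2)=\Z$, and a generator changes the relative first Chern class by one. We use the framing for which the standard trivialization of the canonical bundle of $T^*\nu$ extends over the handle. Then $c_1(Y_j)=0$.

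By construction
\begin{equation}\label{eq:decomp}
Y_j=T^*N_j^\circ\cup R ,
\end{equation}
where the first piece carries the canonical Liouville form. The second piece $R$, its Liouville form, and the overlap, which is the cotangent bundle of a collar of $\partial N_j^\circ$, are independent of $j$.

To obtain a Morse presentation, perturb the Liouville form near the zero section using a Morse function on $N_j$ whose only local maximum lies outside $\overline\nu$. This presentation has a single cocore, which is a cotangent fibre.

\subsection{Products with cotangent bundles}

\begin{prop}\label{prop:product}
If $Q$ is closed and connected with $\chi(Q)=0$, there is a diffeomorphism $Y_0\times T^*Q\to Y_j\times T^*Q$ which preserves the Liouville forms.
\end{prop}

\begin{proof}
By the product formula \cite{KS65}, the Whitehead torsion of $W_j^\circ\times Q$ is $\chi(Q)$ times the image of the torsion of $W_j^\circ$. So it vanishes. The $s$-cobordism theorem gives a diffeomorphism $N_0^\circ\times Q\to N_j^\circ\times Q$ which is the identity near the boundary. Its cotangent lift preserves the canonical forms. By \eqref{eq:decomp} it extends by the identity of $R\times T^*Q$.
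\end{proof}

\subsection{Smooth and almost complex structures}
The first part of the next statement is a relative form of Mazur's stable equivalence theorem \cite{Maz61}.

\begin{prop}\label{prop:diffeo}
Every $Y_j$ is diffeomorphic to $Y_0$. For infinitely many $j$, the almost complex structures of the $Y_j$ pull back to one and the same homotopy class on $Y_0$.
\end{prop}

\begin{proof}
The relative Euler characteristic of $(W_j^\circ,N_0^\circ)$ is zero. Hence the product vector field near $\partial W_j^\circ$ extends to a nowhere vanishing field on $W_j^\circ$. Its annihilator $\xi\subset T^*W_j^\circ$ restricts to $T^*N_0^\circ$ and $T^*N_j^\circ$ at the two ends.

As $m$ is odd, $T^*N_0$ splits off a trivial line. The cobordism deformation retracts onto the union of $N_0^\circ$ and the side collar. So we get a splitting $\xi=E\oplus\R$ which is a product over the side collar.

Let $\widehat W$ be obtained by attaching half-infinite cylinders to both ends of $W_j^\circ$, and extend $E$ over it. The cobordism $W_j^\circ$ is invertible relative to its side. Inserting infinitely many copies of it and of its inverse gives diffeomorphisms
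\[
N_0^\circ\times\R\cong\widehat W\cong N_j^\circ\times\R
\]
which are the identity over the side collar. Parallel transport along $\R$, for a connection which is a product over that collar, identifies the total space of $E\to\widehat W$ both with $E|_{N_0^\circ}\times\R=T^*N_0^\circ$ and with $E|_{N_j^\circ}\times\R=T^*N_j^\circ$. The resulting diffeomorphism $T^*N_0^\circ\to T^*N_j^\circ$ is the identity over a collar of the boundary. By \eqref{eq:decomp} it extends to $Y_0\to Y_j$.

It remains to see that $Y_0$ has finitely many homotopy classes of almost complex structures with $c_1=0$. For a given orientation, these are sections of a bundle with simply connected fibre $F=SO(2m)/U(m)$, and their differences lie in the groups $H^i(Y_0;\pi_iF)$ for $2\leq i\leq m$. Twice the first difference is the difference of the first Chern classes. It vanishes because $H^2(Y_0;\Z)=\Z$. For $2<i<m$ the groups are finite because $H^i(Y_0;\Q)=0$. For $i=m$ the group is finite because $\pi_mF=\pi_m(SO/U)$ is finite for odd $m$.
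\end{proof}

We now define, for $j$ in the infinite set given by Proposition~\ref{prop:diffeo},
\begin{equation}\label{eq:Xj}
X_j=\begin{cases}Y_j&\text{with }m=n,\text{ if $n\geq5$ is odd},\\
Y_j\times A&\text{with }m=n-3,\text{ if $n\geq8$ is even},\end{cases}
\end{equation}
where $A$ is the plumbing from Proposition~\ref{prop:known}(5). These manifolds are simply connected. Since $N_j\simeq N_0$, Proposition~\ref{prop:known}(1)--(4), which hold over $\Z$, show that $\Tw\cW(X_j)$ is independent of $j$. Together with Propositions~\ref{prop:product} and~\ref{prop:diffeo}, this proves parts (1) and (2) of Theorem~\ref{thm:main}.

\section{Floer torsion as an intersection number}\label{sec:intersection}

In this section $X^{2n}$ is any Weinstein manifold with trivialized canonical bundle, and $\cK$ is a twisted complex of closed branes which is isomorphic to zero. Then $CF(L,\cK)$ is acyclic for every brane $L$, closed or not. The aim is Theorem~\ref{thm:intersection}, which expresses $\tau(L,\cK)$ through the numbers $\tau(D_a,\cK)$.

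\begin{lemm}\label{lem:cocore}
Let $x\in C_a$, and let $\Lambda$ be a germ of a Lagrangian at $x$ transverse to $C_a$. There is a compactly supported Hamiltonian isotopy which preserves $\fc$ and carries $D_a$ to a plane which agrees with $\Lambda$ near $x$.
\end{lemm}

\begin{proof}
Join $D_a\cap C_a$ to $x$ by a path in $C_a$. Since $C_a$ is open in $\fc$, the pair $(X,\fc)$ is isomorphic to $(T^*C_a,C_a)$ near this path. A Hamiltonian which is supported there and vanishes on $C_a$ generates a flow preserving $\fc$.

Such flows act transitively on germs transverse to $C_a$. Indeed, cut-off cotangent lifts move the base point. In coordinates $(q,p)$, a transverse germ at the origin has the form $\{q=dg(p)\}$ with $g=O(|p|^2)$, and it is the image of the fibre under the flow of a cut-off of $\pm g(p)$.
\end{proof}

\begin{prop}\label{prop:local}
Let $L$ be a closed brane which is disjoint from $\fs$ and transverse to the $C_a$. Then
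\begin{equation}\label{eq:local}
\tau(L,\cK)=\sum_a(L\cdot C_a)\,\tau(D_a,\cK).
\end{equation}
\end{prop}

\begin{proof}
The set $L\cap\fc$ is compact and discrete. Call its points $x_1,\dots,x_r$, with $x_i\in C_{a(i)}$. By Lemma~\ref{lem:cocore} there is a plane $\Delta_i$, Hamiltonian isotopic to $D_{a(i)}$, which meets $\fc$ only at $x_i$ and shares with $L$ a small disc $B_i$ around $x_i$. We take the $B_i$ pairwise disjoint.

Give $\Delta_i$ the brane structure and primitive which extend those of $L$ on $B_i$. As a brane it is then isotopic to a shift of $D_{a(i)}$. The isotopy stays transverse to $C_{a(i)}$, so the parity of the shift is given by the sign $\epsilon_i$ of $x_i$ in $L\cdot C_{a(i)}$. By Corollary~\ref{cor:move},
\begin{equation}\label{eq:sign}
\tau(\Delta_i,\cK)=\epsilon_i\,\tau(D_{a(i)},\cK).
\end{equation}

\smallskip\noindent\emph{An energy threshold.}
Choose Liouville domains $\fc\subset V'\Subset V$, so small that
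\[
L\cap V=\bigsqcup_i(\Delta_i\cap V),\qquad \Delta_i\cap V\subset B_i .
\]
Fix a cylindrical almost complex structure outside $V'$. All almost complex structures below agree with it there.

Consider a holomorphic polygon with corners in $V'$, which has one side on $L$ or on some $\Delta_i$, and all other sides on Lagrangians contained in $V'$. If it leaves $V$, it crosses the shell $V\setminus V'$, where the almost complex structure is fixed and the only boundary condition is $L$. By the monotonicity lemma its area is then at least a constant $\hbar>0$. This constant does not depend on the Lagrangians or on the almost complex structures inside $V'$.

Put $c_i=f_L(x_i)$. Choose $\eta>0$ smaller than $\hbar$ and than every nonzero difference $|c_i-c_{i'}|$.

\smallskip\noindent\emph{Shrinking the twisted complex.}
Let $K_1,\dots,K_\ell$ be the terms of $\cK$, and let $\psi^T$ be the Liouville flow. The Lagrangian $\psi^{-T}(K_j)$ is Hamiltonian isotopic to $K_j$. As $T\to\infty$, it enters every neighbourhood of $\fc$, and its primitive $e^{-T}f_{K_j}\circ\psi^T$ tends uniformly to zero.

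Take $T$ large, and perturb slightly so that these Lagrangians and $L$ are pairwise transverse and have no triple points. By Corollary~\ref{cor:move} we may replace $\cK$ by a twisted complex on the new Lagrangians, which we again call $K_j$. This changes none of the torsions in \eqref{eq:local} and \eqref{eq:sign}.

The Maurer--Cartan element is strictly triangular, so only tuples $(L,K_{j_0},\dots,K_{j_d})$ with strictly increasing indices contribute to the differential. For these we use no Hamiltonian perturbation. Regularity is achieved by domain-dependent almost complex structures inside $V'$, which every polygon enters. We use the same almost complex structures for the tuples $(\Delta_i,K_{j_0},\dots,K_{j_d})$.

\smallskip\noindent\emph{The filtration.}
Every generator of $CF(L,\cK)$ lies in one of the discs $B_i$, as close to $x_i$ as we wish. Consider a polygon which contributes to the differential, with input in $B_i$ and output in $B_{i'}$. By Stokes' theorem its area is the sum of the increments of the primitives along its sides. There are at most $\ell$ sides on the $K_j$, so for large $T$
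\[
\bigl|\operatorname{area}-(c_{i'}-c_i)\bigr|<\eta ,
\]
after replacing all $c_i$ by $-c_i$ if the orientation convention requires it. Areas are positive, hence $c_{i'}\geq c_i$. Thus the numbers $c_i$ filter $CF(L,\cK)$.

If $c_{i'}=c_i$, the area is less than $\hbar$, and the polygon stays in $V$. Its side on $L$ is connected, so that side lies in $B_i$ and $i'=i$. The polygon therefore also contributes to $CF(\Delta_i,\cK)$.

Conversely, the same estimate shows that every polygon for $CF(\Delta_i,\cK)$ has area less than $\hbar$. It stays in $V$ and is a polygon for $CF(L,\cK)$; in particular it is regular. Degrees, signs and holonomies match, because the two brane structures agree on $B_i$. We conclude that
\[
\operatorname{gr}CF(L,\cK)=\bigoplus_iCF(\Delta_i,\cK)
\]
as Hermitian complexes. Each summand is acyclic. Proposition~\ref{prop:torsion}(1) and \eqref{eq:sign} now give \eqref{eq:local}.
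\end{proof}

Let $X_{\mathrm{sub}}$ be the union of the subcritical handles. The Liouville flow shrinks it into any neighbourhood of $\fs$. The cores form a basis of $H_n(X,X_{\mathrm{sub}};\R)$, and $H_n(X;\R)$ is the kernel of the boundary map on this group.

\begin{theorem}\label{thm:intersection}
The chain $c(\cK)=\sum_a\tau(D_a,\cK)\,C_a$ is a cycle, and for every closed brane $L$
\[
\tau(L,\cK)=[L]\cdot c(\cK).
\]
\end{theorem}

\begin{proof}
A closed brane $L$ disjoint from $\fs$ has a dual class $L^*\in H^n(X,X_{\mathrm{sub}};\R)$. A generic small Hamiltonian perturbation of any closed brane satisfies the hypotheses of Proposition~\ref{prop:local}, which then says that $\tau(L,\cK)=\langle L^*,c(\cK)\rangle$. So it suffices to prove that $\partial c(\cK)=0$.

The group $H^{n-1}(X_{\mathrm{sub}};\R)$ is spanned by the classes $e^*$ dual to the $(n-1)$-dimensional stable manifolds $e$. Fix such an $e$, which is open in $\fs$, and a point $y\in e$. Take any closed brane, for instance a term of $\cK$. By a Hamiltonian isotopy, move it to a brane $L_0$ which meets $\fs$ only at $y$ and has $T_yL_0\cap T_ye=0$. This is possible by general position, because $\dim\fs<n$.

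Let $L_s$ be the image of $L_0$ under the flow of a Hamiltonian field which is transverse at $y$ to the hyperplane $T_yL_0+T_ye$. For small $\varepsilon$, the trace of $\{L_s\}_{|s|\leq\varepsilon}$ meets $\fs$ once, transversally, at $y$. Hence
\[
L_\varepsilon^*-L_{-\varepsilon}^*=\pm\delta e^*,
\]
where $\delta$ is the coboundary map of the pair $(X,X_{\mathrm{sub}})$. The branes $L_{\pm\varepsilon}$ have the same torsion against $\cK$ by Corollary~\ref{cor:move}. So $\langle e^*,\partial c(\cK)\rangle=0$ for all $e$.
\end{proof}

\begin{cor}\label{cor:objects}
Suppose that the intersection form on $H_n(X;\R)$ vanishes. Let $\cL$ and $\cK$ be any twisted complexes of closed branes with $HF(\cL,\cK)=0$. Then $\tau(\cL,\cK)$ depends only on the isomorphism classes of $\cL$ and $\cK$ in $\Tw\cF(X)$.
\end{cor}

\begin{proof}
Let $g:\cK\to\cK'$ be an isomorphism. Then $\Cone g\cong0$, and
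\[
\tau(\cL,\cK')-\tau(\cL,\cK)=\tau(\cL,\Cone g)=\sum_i\tau(L_i,\Cone g),
\]
where the $L_i$ are the terms of $\cL$. Every summand vanishes by Theorem~\ref{thm:intersection}. The arguments of this section apply equally to $CF(\cK,L)$, with the filtration reversed, and this gives invariance in the first variable.
\end{proof}

\section{A symplectic invariant}\label{sec:invariant}

Let $X$ be a Liouville manifold with $c_1(X)=0$ and $H^1(X;\Z)=0$. The trivialization of its canonical bundle is then unique up to homotopy.

\begin{defi}
A \emph{block} of $X$ is an equivalence class of closed branes, for the equivalence relation generated by $HF(L,K)\neq0$. For distinct blocks $\mathfrak a,\mathfrak b$, let $T(\mathfrak a,\mathfrak b)\subset\R$ be the subgroup generated by the numbers $\tau(L,K)$ with $L\in\mathfrak a$ and $K\in\mathfrak b$. Let $\cT(X)$ be the set of all these subgroups.
\end{defi}

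\begin{lemm}\label{lem:invariant}
The number of blocks and the set $\cT(X)$ are invariant under arbitrary symplectomorphisms.
\end{lemm}

\begin{proof}
A symplectomorphism $\Phi:X\to X'$ is exact, since $H^1=0$. It therefore induces a bijection of closed branes. Given $L$ and $K$, choose a Liouville domain $V\subset X$ which contains them and the support of the Hamiltonian perturbation. Choose $J$ of contact type near $\partial V$.

On $X'$ use an almost complex structure which equals $\Phi_*J$ near $\Phi(V)$ and is cylindrical at infinity. The integrated maximum principle \cite[Lem.~7.2]{AS10}, applied with the primitive $\Phi_*\lambda$, confines all strips to $\Phi(V)$. So the two Hermitian complexes coincide. By Proposition~\ref{prop:continuation}, their torsion does not depend on these choices.
\end{proof}

We compute the invariant in the following setting. Let $N$ be a homotopy lens space of dimension $m\geq3$, with fundamental group $\Z/p$. Let $Y$ be obtained from $T^*N$ by attaching subcritical handles, with $c_1(Y)=0$ and $H^1(Y;\Z)=0$. Let $Q$ be closed, simply connected and spin, possibly a point. Let $Z$ be either a point or the plumbing $A$, and put
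\[
X=Y\times Z\times T^*Q .
\]
If $Z$ is a point, let $s=1$ and $S_1=Z$. If $Z=A$, let $s=2$ and let $S_1,S_2$ be the two zero sections. For a character $\alpha$ of $\Z/p$ and $1\leq a\leq s$, let $P_{\alpha,a}$ be the Lagrangian $N\times S_a\times Q$ with the line bundle $\alpha$.

Subcritical handles do not change $H_m$. So the middle homology of $X$ consists of classes $[N]\times z$. Since $N\cdot N=\pm\chi(N)=0$, the intersection form of $X$ vanishes, and Corollary~\ref{cor:objects} applies.

\begin{lemm}\label{lem:clean}
One has $HF(P_{\alpha,a},P_{\alpha,b})\neq0$ for all $a,b$. If $\alpha\neq\beta$, then $HF(P_{\alpha,a},P_{\beta,b})=0$ and
\[
\tau(P_{\alpha,a},P_{\beta,b})=\pm\chi(S_a\cap S_b)\,\chi(Q)\,\rho(N;\alpha^{-1}\beta).
\]
\end{lemm}

\begin{proof}
The two Lagrangians meet cleanly along the connected manifold $M=N\times(S_a\cap S_b)\times Q$. After a small perturbation all generators have nearly the same action, so all strips stay near $M$. For suitable data, the Floer complex is then a shift of a Morse complex of $M$ \cite{Poz99}. Its coefficients are twisted by $\alpha^{-1}\beta$, and by an orientation system which is trivial because $H^1(M;\Z/2)=0$. The lemma follows from Proposition~\ref{prop:continuation} and the product formula for $\rho$.
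\end{proof}

The next argument, which builds compact objects out of simple modules over a connective algebra, is the one used by Abouzaid--Smith for plumbings \cite{ASm12}.

\begin{lemm}\label{lem:resolve}
For every closed brane $K$ of $X$ there is a unique character $\alpha$ such that $K$ is isomorphic to a twisted complex whose terms are shifts of the $P_{\alpha,a}$. Two closed branes lie in the same block if and only if they have the same character.
\end{lemm}

\begin{proof}
The manifold $X$ has a presentation with $s$ cocores, each a product of cocores of the factors. Let $D$ be their sum and $\cA$ its endomorphism algebra in $\cW(X)$. By Proposition~\ref{prop:known}(2)--(5), $\cA$ has no cohomology in positive degrees. Moreover $H^0\cA$ is $\C[\Z/p]$, tensored with the path algebra of the $A_2$ quiver when $Z=A$. So $H^0\cA$ has exactly $ps$ simple modules.

By Proposition~\ref{prop:known}(1), the functor $K\mapsto CF(D,K)$ from $\Tw\cF(X)$ to $\cA$-modules is cohomologically fully faithful. Since $\cA$ is connective, a module with cohomology in a single degree is determined by the corresponding $H^0\cA$-module. By truncation and composition series, every module with finite-dimensional cohomology is an iterated extension of shifts of simple $H^0\cA$-modules.

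Each $P_{\alpha,a}$ meets $D$ transversally in one point, so it is sent to a shift of a simple module. No two of these branes are isomorphic up to shift: for different $\alpha$ they are orthogonal, and for different $a$ they meet different cocores. There are $ps$ of them, so they account for all the simple modules. Hence $K$ is isomorphic to a twisted complex on shifts of the $P_{\alpha,a}$.

By Lemma~\ref{lem:clean}, the subcategories generated by the branes with different characters are mutually orthogonal. Thus $K\cong\bigoplus_\alpha\cK_\alpha$, where $\cK_\alpha$ involves only the character $\alpha$. As $HF^0(K,K)=\C$, exactly one summand is nonzero.

Branes with different characters are orthogonal. If $K$ has character $\alpha$, then $HF(P_{\alpha,a},K)\neq0$ for some $a$, since otherwise $HF(K,K)=0$. By Lemma~\ref{lem:clean}, $K$ lies in the block of $P_{\alpha,1}$.
\end{proof}

\begin{prop}\label{prop:compute}
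The manifold $X$ has $p$ blocks, and
\[
\cT(X)=\bigl\{\chi(Q)\,\rho(N;\alpha)\,\Z\ :\ \alpha\neq1\bigr\}.
\]
\end{prop}

\begin{proof}
Let $L$ and $K$ have characters $\alpha\neq\beta$, and let $\cL\cong L$ and $\cK\cong K$ be the twisted complexes of Lemma~\ref{lem:resolve}. By Corollary~\ref{cor:objects}, $\tau(L,K)=\tau(\cL,\cK)$. The complex $CF(\cL,\cK)$ is filtered by shifts of the acyclic complexes $CF(P_{\alpha,a},P_{\beta,b})$. By Lemma~\ref{lem:clean}, its torsion is an integer multiple of $\chi(Q)\rho(N;\alpha^{-1}\beta)$. This number itself occurs up to sign, for a pair $(a,b)$ such that $S_a\cap S_b$ is a point.
\end{proof}

The manifolds $X_j\times T^*Q$, with $X_j$ as in \eqref{eq:Xj}, are of the form just considered. By Proposition~\ref{prop:compute} and \eqref{eq:rhoNj}, the groups in $\cT(X_j\times T^*Q)$ are cyclic, and the largest of their nonnegative generators is
\[
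|\chi(Q)|\Bigl(\tfrac k4\log5+\bigl(\tfrac k2+4j\bigr)\log\varphi\Bigr).
\]
When $\chi(Q)\neq0$ this is strictly increasing in $j$. By Lemma~\ref{lem:invariant} the manifolds $X_j\times T^*Q$ are pairwise not symplectomorphic. This proves part (3), and with it Theorem~\ref{thm:main}.

\section{Lens spaces with subcritical handles}\label{sec:lens}

\subsection{Recovering the lens space}
Abouzaid--Kragh showed that a lens space is determined by its cotangent bundle \cite[Cor.~1.1]{AK18}. For odd prime order, this remains true after the fundamental group has been killed by subcritical handles.

\begin{theorem}\label{thm:lens}
Let $N$ and $N'$ be linear lens spaces of dimension $2k-1\geq3$ whose fundamental groups have odd prime order. Let $Y$ and $Y'$ be obtained from $T^*N$ and $T^*N'$ by attaching subcritical handles, with $c_1=0$ and $H^1(-;\Z)=0$. If $Y$ and $Y'$ are symplectomorphic, then $N$ and $N'$ are diffeomorphic.
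\end{theorem}

\begin{proof}
Counting blocks shows that the two groups have the same order $p$. Let $\zeta=e^{2\pi i/p}$, let $r_1,\dots,r_k$ be the inverses modulo $p$ of the rotation numbers of $N$, and put
\[
\omega=\prod_{i=1}^k(\zeta^{r_i}-1)(\zeta^{-r_i}-1)\in\Q(\zeta).
\]
The numbers $e^{2\rho(N;\alpha)}$ for $\alpha\neq1$ are the Galois conjugates of $\omega$. Define $r_i'$ and $\omega'$ from $N'$ in the same way.

By Lemma~\ref{lem:invariant} and Proposition~\ref{prop:compute}, $\omega'=\sigma(\omega)^{\pm1}$ for some automorphism $\sigma:\zeta\mapsto\zeta^c$. Both $\omega$ and $\omega'$ have norm $p^{2k}$, so the exponent is $+1$. The equality then holds for all Galois conjugates. By Franz's independence lemma \cite[\S12]{Mil66}, the multisets $\{\pm r_i'\}$ and $\{\pm cr_i\}$ agree modulo $p$. So $N$ and $N'$ are isometric.
\end{proof}

\subsection{Examples}

\begin{exam}
The lens spaces $L(7,1)$ and $L(7,2)$ are homotopy equivalent but not diffeomorphic. Attach to each cotangent bundle a $2$-handle which kills the fundamental group, framed so that $c_1=0$. The results are simply connected Weinstein $6$-manifolds with equivalent wrapped Fukaya categories. By Theorem~\ref{thm:lens} they are not symplectomorphic. We do not know whether they become symplectomorphic after multiplication by $T^*S^1$.
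\end{exam}

\begin{exam}
Let $K$ be a closed brane, and let $\cK$ be the cone of $z$ times the identity of $K$, with $z\in\C^*$. Then $CF(L,\cK)$ is the cone of a map homotopic to multiplication by $z$ on $CF(L,K)$. Its torsion is $\pm([L]\cdot[K])\log|z|$, and $c(\cK)=\pm\log|z|\,[K]$. So the class in Theorem~\ref{thm:intersection} need not vanish.
\end{exam}

\end{document}
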